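\documentclass[11pt,a4paper,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate,hyperref}
\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}\newcommand{\T}{\mathbb T}
\newcommand{\cM}{\mathcal M}\newcommand{\cS}{\mathcal S}\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Lip}{Lip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Block code isomorphism beyond Besicovitch covering numbers:\\ rigidity and a dichotomy}
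\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Besicovitch covering numbers are invariants for block code equivalence of sequences with discrete spectrum. We study the classification problem behind them. Our main result is a rigidity theorem for all ergodic processes and all minimal subshifts, of any entropy. Every homomorphism from a Bernoulli action of a non-amenable group into block code isomorphism is almost everywhere trivial, and every ergodic action with a countable-to-one homomorphism is weakly compact. In particular, not even the universal treeable equivalence relation is Borel reducible to conjugacy of minimal subshifts. We then fix the Besicovitch metric of an aperiodic process with discrete spectrum up to bi-Lipschitz equivalence, and with it the spectrum and the growth of the covering numbers. The remaining isomorphism problem is hyperfinite for codings of rotations by intervals. In every other case, including the square-free numbers, it is not even treeable.
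\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Besicovitch geometry of a process}\label{subsec:geometry}

Let $\cM$ be the set of all ergodic shift-invariant probability measures on the spaces $A^\Z$, where $A\subset\N$ is finite. For $\mu\in\cM$ put
\[
\delta_\mu(n):=\mu\{x:x_0\neq x_n\}\qquad(n\in\Z).
\]
If $x$ is generic for $\mu$, this is the Besicovitch distance between $x$ and its $n$-th shift. By \cite[Thms.~2.9 and 2.10]{KK}, $\mu$ has discrete spectrum if and only if $\Z$ is totally bounded for the pseudo-metric $\delta_\mu(n-n')$, and then $\mu$ is measurably isomorphic to the rotation by $1$ on the completion. The covering numbers of this pseudo-metric are the \emph{Besicovitch covering numbers}. Their polynomial growth rate is the amorphic complexity of \cite{FGJ}.

Call $\mu,\nu\in\cM$ \emph{block code isomorphic}, $\mu\cong\nu$, if there are block codes $F,F'$ with $F_*\mu=\nu$ and $F'\circ F=\mathrm{id}$ $\mu$-a.e. Equivalently, some $\mu$-generic sequence and some $\nu$-generic sequence are images of each other under block codes. A block code of length $M$ increases $\delta_\mu$ at most by the factor $M$. So the isomorphism class of $\mu$ lies in its \emph{geometry class}
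\[
\cC(\mu):=\{\nu\in\cM:\ C^{-1}\delta_\mu\le\delta_\nu\le C\delta_\mu\text{ for some }C\ge1\}.
\]
If $\mu$ has discrete spectrum, all members of $\cC(\mu)$ have the same discrete spectrum, and their covering numbers agree up to a constant factor in the radius.

Kasjan and Keller \cite{KK} used covering numbers to separate $\mathcal B$-free Toeplitz sequences, and codings of the golden rotation, on which the classical invariants agree. This raises two questions. How much of the isomorphism problem is left inside a geometry class? And how complicated is the whole problem?

\subsection{Block code isomorphism as a classification problem}\label{subsec:classification}

Let $\cS$ be the set of all minimal subshifts of the spaces $A^\Z$, and write $X\cong Y$ for topological conjugacy. There are only countably many block codes, and $\cong$ is a countable Borel equivalence relation on $\cM$ and on $\cS$.

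We use the terminology of \cite{JKL}. A relation $E$ is \emph{Borel reducible} to $E'$ if there is a Borel map $\Phi$ with $zEz'\Leftrightarrow\Phi(z)E'\Phi(z')$. A countable Borel equivalence relation is \emph{hyperfinite} if it is the orbit relation of a Borel $\Z$-action, \emph{treeable} if its classes are the components of an acyclic Borel graph, and \emph{universal} if all countable Borel equivalence relations are reducible to it. Hyperfinite relations are treeable. Both properties pass to Borel subrelations and to countable relations which are reducible to the given one. The orbit relation $E_{\infty T}$ of the free group $\mathbb F_2$ on the free part of $\{0,1\}^{\mathbb F_2}$ is treeable, and every treeable relation is reducible to it. It is not universal.

Conjugacy of arbitrary subshifts is universal by a theorem of Clemens \cite{Cl}. The complexity for minimal subshifts is asked for in \cite{GJS,ST}. Conjugacy is hyperfinite on Toeplitz subshifts with growing blocks \cite{Ka} and on minimal subshifts of finite rank \cite{LP}. For all of $\cS$, the strongest upper bound known to us is the recent result of Deka and Kwietniak, reported in \cite[Sec.~1]{LP}, that conjugacy is not universal.

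Our results, Theorems~\ref{theo:rigidity} and~\ref{theo:dichotomy}, can be summarized as follows.
\begin{equation}\label{eq:summary1}
\parbox{0.88\textwidth}{\textbf{For all ergodic processes and all minimal subshifts:}\\
Only weakly compact ergodic group actions can be embedded in $\cong$, and Bernoulli actions of non-amenable groups cannot even be mapped to it non-trivially. In particular, $E_{\infty T}$ is not Borel reducible to $\cong$.}
\end{equation}
\begin{equation}\label{eq:summary2}
\parbox{0.88\textwidth}{\textbf{For the geometry class of an aperiodic $\mu$ with discrete spectrum:}\\
If $\mu$ codes a rotation by finitely many intervals, then $\cong$ is hyperfinite on $\cC(\mu)$ and has an explicit complete invariant. Otherwise $\cong$ is not treeable on $\cC(\mu)$, and it is incomparable with $E_{\infty T}$.}
\end{equation}
The proof of \eqref{eq:summary2} embeds a profinite action of a non-amenable group. So for processes, ``weakly compact'' in \eqref{eq:summary1} cannot be improved to ``amenable''. We do not decide whether it can be for minimal subshifts, and the question whether conjugacy of Toeplitz subshifts is hyperfinite \cite{ST} remains open.

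\subsection{Plan of the paper}

Section~\ref{sec:rigidity} proves \eqref{eq:summary1}. We regard a point $z$ of a group action as an unknown parameter, and a block of length $n$ of the associated process as an observation of $z$. This block carries only $o(n)$ information about $z$, whatever the entropy of the process. So for suitable $n$, the few boundary symbols lost under a block code carry almost none, and the Hellinger affinities of the block distributions form an almost invariant operator.

In Section~\ref{sec:discrete} we turn to discrete spectrum and prove \eqref{eq:summary2}. Two lemmas are proved in Section~\ref{sec:proofs}.

\section{Group actions inside block code isomorphism}\label{sec:rigidity}

\subsection{The rigidity theorem}

Let a countable group $\Gamma$ act ergodically on a standard probability space $(Z,m)$, preserving $m$, and let $U_\gamma\phi=\phi\circ\gamma^{-1}$ on $L^2(m)$. A measurable map $\Phi:Z\to\cM$ or $\Phi:Z\to\cS$ is a \emph{homomorphism} if $\Phi(\gamma z)\cong\Phi(z)$ for all $\gamma$ and a.e.\ $z$. The codes may depend on $z$, and no bound on their lengths is assumed.

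The action is \emph{weakly compact} in the sense of Ozawa and Popa \cite[Sec.~3]{OP} if there is a state on the bounded operators on $L^2(m)$ which restricts to $m$ on $L^\infty(m)$ and is invariant under conjugation by all $U_\gamma$ and by all unitaries in $L^\infty(m)$. Profinite actions are weakly compact. By a \emph{Bernoulli action} we mean the shift on $B^\Gamma$, $B$ finite, with an i.i.d.\ measure.

\begin{theorem}\label{theo:rigidity}
Let $\Phi:Z\to\cM$ or $\Phi:Z\to\cS$ be a homomorphism.
\begin{enumerate}[a)]
\item If $\Gamma$ is non-amenable and the action is Bernoulli, then $\Phi$ maps a set of full measure into a single $\cong$-class.
\item If $\Phi$ is countable-to-one, then the action is weakly compact. If moreover $m$ has no atoms, then the diagonal action on $Z\times Z$ has no spectral gap.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{coro:rigidity}
None of the following is Borel reducible to $\cong$ on $\cM$ or on $\cS$: the relation $E_{\infty T}$, the orbit relation of $\mathrm{SL}_2(\Z)$ on $\T^2$, and the orbit relation of a weakly mixing action of a Kazhdan group on an atomless probability space.
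\end{corollary}

\begin{proof}
A reduction is a countable-to-one homomorphism. For $E_{\infty T}$ apply a). In the other two cases the diagonal action has a spectral gap, so b) applies. For $\mathrm{SL}_2(\Z)$ this holds because non-zero characters of $\T^4$ have amenable stabilizers, and for Kazhdan groups because the diagonal action is ergodic.
\end{proof}

Discarding an invariant null set, we may assume that $\Phi$ is Borel and that $\Phi(\gamma z)\cong\Phi(z)$ everywhere. We may also assume that all $\Phi(z)$ live on one alphabet $A$. Indeed, some $A$ works on a set of positive measure, and we can replace $\Phi(z)$ by $\Phi(\gamma z)$, where $\gamma$ is the first group element that moves $z$ into this set. This preserves the class of $\Phi(z)$ and the property of being countable-to-one.

\subsection{The affinity operator of an observation}

Regard $z$ as a random variable with law $m$. An \emph{observation} is a countably valued random variable $W$, jointly distributed with $z$. Write $p_z(w)=\mathbb P(W=w\mid z)$, and let $\rho_W$ be the operator on $L^2(m)$ with kernel
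\[
\rho_W(z,z')=\sum_w\sqrt{p_z(w)\,p_{z'}(w)}\ \in[0,1].
\]
Thus $\rho_W=\sum_w\xi_w\otimes\xi_w$ with $\xi_w(z)=\sqrt{p_z(w)}$. This operator is positive, and $\Tr(\rho_W\phi)=\int\phi\,dm$ for $\phi\in L^\infty(m)$. Observations which determine each other have the same operator. We write $\|\cdot\|_1$ for the trace norm and for the $\ell^1$-norm, and $H$ and $I$ for Shannon entropy and mutual information, with natural logarithms.

\begin{lemma}\label{lemma:affinity}
Let $W,W'$ be observations with conditional laws $p_z,p'_z$.
\begin{enumerate}[a)]
\item $\|\rho_W-\rho_{W'}\|_1\le2\left(\int\|p_z-p'_z\|_1\,dm\right)^{1/2}\le3\,\mathbb P(W\ne W')^{1/2}$.
\item $\|\rho_{(W,W')}-\rho_W\|_1\le2\,I(z;W'\mid W)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:hellinger}
\|\rho_W-\rho_{W'}\|_1\le\sum_w\|\xi_w-\xi'_w\|_2\,(\|\xi_w\|_2+\|\xi'_w\|_2)
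\le2\Big(\int\sum_w\big(\sqrt{p_z(w)}-\sqrt{p'_z(w)}\big)^2dm\Big)^{1/2}.
\end{equation}
The inner sum is at most $\|p_z-p'_z\|_1$, which gives a). It is also at most the relative entropy of $p_z$ with respect to $p'_z$.

For b), apply \eqref{eq:hellinger} to the conditional law of $(W,W')$ and to
\[
q_z(w,w')=p_z(w)\,\mathbb P(W'=w'\mid W=w).
\]
The mean relative entropy is $I(z;W'\mid W)$. The kernel formed from $q$ equals that of $\rho_W$, since the second factor does not depend on $z$.
\end{proof}

A countable measurable partition $\cP$ of $Z$ is itself an observation, and
\[
\rho_{(\cP,W)}=E_\cP\rho_W,\qquad\text{where }E_\cP\rho:=\sum_{P\in\cP}1_P\,\rho\,1_P .
\]
The map $E_\cP$ does not increase the trace norm, and $E_\cR E_\cP=E_\cR$ if $\cR$ refines $\cP$. Finally let $\rho^\gamma:=U_\gamma^{-1}\rho\,U_\gamma$. This operator has the kernel $\rho(\gamma z,\gamma z')$.

\subsection{Almost invariance}

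A minimal subshift may have many invariant measures. The next lemma provides a choice that is almost compatible with all conjugacies. For an invariant measure $\mu$ let $\mu|_N$ be the law of $(x_1,\dots,x_N)$.

\begin{lemma}\label{lemma:choice}
There are shift-invariant probability measures $\mu_z^N$ on $A^\Z$ $(N\in\N)$, measurable in $z$, with the following properties.
\begin{enumerate}[a)]
\item $\mu_z^N=\Phi(z)$ if $\Phi$ maps to $\cM$, and $\mu_z^N$ is supported by $\Phi(z)$ if $\Phi$ maps to $\cS$.
\item If $F$ is a block code isomorphism from $\Phi(z)$ to $\Phi(z')$, then $\big\|(F_*\mu_z^N)|_N-\mu_{z'}^N|_N\big\|_1\to0$.
\item If $x$ has conditional law $\mu^N_z$ given $z$, then $I(z;x_1,\dots,x_N)=o(N)$.
\end{enumerate}
\end{lemma}
\noindent The proof is given in Subsection~\ref{subsec:choice}.

For each $N$ let $x$ be as in c). The function $i_N(n):=I(z;x_1,\dots,x_n)$ is non-negative and non-decreasing. Choose integers $r_N\to\infty$ with $r_N(1+i_N(N))/N\to0$. The interval $[N/2,N]$ contains about $N/(8r_N)$ non-overlapping intervals of length $4r_N$. Hence there are $n=n(N)\in[N/2,N]$ with\footnote{Frisch and Tamuz \cite{FT} choose block lengths in a similar way for the word complexity of a subshift of entropy zero. Using the information about a parameter instead removes the restriction on the entropy.}
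\begin{equation}\label{eq:flat}
\eta_N:=i_N(n+2r_N)-i_N(n-2r_N)\longrightarrow0 .
\end{equation}
Put $W_N:=(x_1,\dots,x_{n(N)})$ and $\rho_N:=\rho_{W_N}$.

\begin{proposition}\label{prop:invariance}
\begin{enumerate}[a)]
\item For each $\gamma\in\Gamma$ and $\epsilon>0$ there is a finite partition $\cP$ with
\[
\limsup_{N\to\infty}\|E_\cP(\rho_N-\rho_N^\gamma)\|_1\le\epsilon .
\]
\item If $\Phi_*m$ has no atoms, then $\rho_N\to0$ in the Hilbert--Schmidt norm.
\end{enumerate}
\end{proposition}

\begin{proof}
a) Choose, measurably in $z$, a block code isomorphism $F_z$ from $\Phi(z)$ to $\Phi(\gamma z)$ and an inverse code $F'_z$. For large $r$, both have radius at most $r$ on a set $Z_0$ with $m(Z\setminus Z_0)\le\epsilon^2/8$. Let $\cP$ consist of $Z\setminus Z_0$ and of the finitely many subsets of $Z_0$ on which $(F_z,F_z')$ is constant. Put $y=F_z(x)$ if $z\in Z_0$, and $y=x$ otherwise. Consider the observations
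\[
W^-=(x_{1+r},\dots,x_{n-r}),\qquad Y=(y_1,\dots,y_n),\qquad W^+=(x_{1-r},\dots,x_{n+r}).
\]
Then $(\cP,W^+)$ determines $Y$, and $(\cP,Y)$ determines $W^-$. Since $\cP$ is a function of $z$, the chain rule and stationarity give, as soon as $r_N\ge r$,
\[
I(z;W^+\mid\cP,Y)\le I(z;W^+\mid\cP,W^-)\le I(z;W^+\mid W^-)=i_N(n+2r)-i_N(n-2r)\le\eta_N .
\]
By Lemma~\ref{lemma:affinity}b), $\|\rho_{(\cP,W^+)}-\rho_{(\cP,Y)}\|_1\le2\sqrt{\eta_N}$. The same argument applies to $W_N$ in place of $Y$. So \eqref{eq:flat} yields $\|E_\cP(\rho_N-\rho_Y)\|_1\to0$.

The operator $\rho_N^\gamma$ belongs to the conditional laws $\mu^N_{\gamma z}|_n$. For $z\in Z_0$, the conditional law of $Y$ is $(F_{z*}\mu_z^N)|_n$. By Lemma~\ref{lemma:choice}b), dominated convergence and Lemma~\ref{lemma:affinity}a),
\[
\limsup_{N\to\infty}\|\rho_Y-\rho_N^\gamma\|_1\le2\sqrt{2\,m(Z\setminus Z_0)}\le\epsilon .
\]

b) Here $\Phi(z)\ne\Phi(z')$ for a.e.\ pair $(z,z')$. Distinct ergodic measures give mutually singular laws of $(x_i)_{i\ge1}$, and distinct minimal subshifts have no long words in common. In both cases $\rho_N(z,z')\to0$. The kernels are bounded by $1$, so they tend to $0$ in $L^2(m\times m)$.
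\end{proof}

\subsection{Proof of Theorem~\ref{theo:rigidity}}

It remains to remove the partition from Proposition~\ref{prop:invariance}a). For Bernoulli actions we test against operators that ignore finitely many coordinates. The resulting argument is a relative of the usual proof of their strong ergodicity, see \cite{JS}.

\begin{proof}[Proof of part a)]
If $\Phi_*m$ has an atom, the preimage of its class is invariant and has positive measure, so it has full measure. We assume that there is no atom and show that $\Gamma$ is amenable.

For finite $S\subset\Gamma$ let $\Pi_S$ be the orthogonal projection onto the span of the products $\prod_{g\in S}\phi_g(z_g)$ in which each $\phi_g$ has mean zero. These projections have finite rank, they sum to the identity, and $U_\gamma\Pi_SU_\gamma^{-1}=\Pi_{\gamma S}$. Hence $\beta_N(S):=\Tr(\rho_N\Pi_S)$ is a probability distribution on the finite subsets of $\Gamma$, and $\Tr(\rho_N^\gamma\Pi_S)=\beta_N(\gamma S)$. By Proposition~\ref{prop:invariance}b),
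\begin{equation}\label{eq:escape}
\beta_N(S)\to0\quad\text{for each }S.
\end{equation}

Fix a symmetric subadditive length function $|\cdot|$ on $\Gamma$ with finite balls. Put $\omega(g)=1+|g|$, $\omega(S)=\sum_{g\in S}\omega(g)$, and $u_S=\omega1_S/\omega(S)\in\ell^1(\Gamma)$, with $u_\emptyset=0$. As $S$ leaves every finite collection of sets, $\omega(S)\to\infty$. Also $\#S/\omega(S)\to0$, because $\#S\le\omega(S)/R+\#\{\omega\le R\}$ for every $R$. So for fixed $\gamma$ and fixed finite $T\subset\Gamma$,
\begin{equation}\label{eq:weights}
\|u_{S\setminus T}-u_S\|_1\le\frac{2\omega(T)}{\omega(S)}\to0,\qquad
\|u_{\gamma S}-\gamma u_S\|_1\le\frac{2|\gamma|\,\#S}{\omega(S)}\to0 .
\end{equation}
Let $q_N=\sum_S\beta_N(S)u_S$. Then $q_N\ge0$ and $\|q_N\|_1\to1$.

Fix $\gamma$ and $\epsilon$, and take $\cP$ from Proposition~\ref{prop:invariance}a). There are a finite $T\subset\Gamma$ and a partition $\cP'$, depending only on the coordinates in $T$, whose labels agree with those of $\cP$ outside a set of measure $\epsilon^2$. Two applications of Lemma~\ref{lemma:affinity}a) give
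\[
\limsup_{N\to\infty}\|E_{\cP'}(\rho_N-\rho_N^\gamma)\|_1\le7\epsilon .
\]
For $\psi\in\ell^\infty(\Gamma)$ with $\|\psi\|_\infty\le1$ let $D=\sum_S\langle\psi,u_{S\setminus T}\rangle\Pi_S$. Then $\|D\|\le1$, and $D$ acts only on the second factor of $L^2(B^T)\otimes L^2(B^{\Gamma\setminus T})$. So it commutes with $1_P$ for all $P\in\cP'$, and $\Tr(DE_{\cP'}\rho)=\Tr(D\rho)$ for every trace class operator $\rho$. Taking the supremum over $\psi$, we obtain
\[
\limsup_{N\to\infty}\Big\|\sum_S\beta_N(S)\,u_{S\setminus T}-\sum_S\beta_N(\gamma S)\,u_{S\setminus T}\Big\|_1\le7\epsilon .
\]
By \eqref{eq:escape} and \eqref{eq:weights}, the two sums are $q_N+o(1)$ and $\gamma^{-1}q_N+o(1)$. As $\epsilon$ was arbitrary, $\|q_N-\gamma^{-1}q_N\|_1\to0$ for all $\gamma$. This is Reiter's condition for amenability.
\end{proof}

\begin{proof}[Proof of part b)]
By the Lusin--Novikov theorem \cite[18.10]{Ke} there is a countable Borel partition $\cQ$ such that $\Phi$ is injective on each atom. We claim that every countable Borel partition $\cP$ can be predicted from $(\cQ,W_N)$ with error probability tending to $0$.

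If $\Phi$ maps to $\cM$, the sequence $(x_i)_{i\ge1}$ almost surely determines $\Phi(z)$, and together with $\cQ$ it determines $z$. The claim follows from martingale convergence. If $\Phi$ maps to $\cS$, use inner regularity to choose compact sets $K_{P,Q}\subseteq\Phi(P\cap Q)$ in the Hausdorff metric, for finitely many $P\in\cP$ and $Q\in\cQ$, such that the sets $P\cap Q\cap\Phi^{-1}K_{P,Q}$ cover $Z$ up to small measure. The union of the members of $K_{P,Q}$ is a subshift. For fixed $Q$ and different $P$ these subshifts are disjoint, so they share no long words. This proves the claim.

Let $\tau_N=E_\cQ\rho_N$. The claim and Lemma~\ref{lemma:affinity}a) show that
\begin{equation}\label{eq:diagonal}
\|E_\cP\tau_N-\tau_N\|_1\to0\quad\text{for every countable partition }\cP .
\end{equation}
Given $\gamma$ and $\epsilon$, take $\cP$ from Proposition~\ref{prop:invariance}a) and put $\cR=\cP\vee\cQ\vee\gamma^{-1}\cQ$. Both $\cR$ and $\gamma\cR$ refine $\cQ$. By \eqref{eq:diagonal},
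\[
E_\cR\rho_N=\tau_N+o(1),\qquad E_\cR\rho_N^\gamma=(E_{\gamma\cR}\rho_N)^\gamma=\tau_N^\gamma+o(1)
\]
in trace norm. Since $\cR$ refines $\cP$, we get $\limsup\|\tau_N-\tau_N^\gamma\|_1\le\epsilon$, and so $\|\tau_N-\tau_N^\gamma\|_1\to0$.

By \eqref{eq:diagonal} we also have $\|v\tau_Nv^*-\tau_N\|_1\to0$ for unitary step functions $v$, and by uniform approximation for all unitary $v\in L^\infty(m)$. Any weak$^*$ accumulation point of the states $\Tr(\tau_N\,\cdot\,)$ therefore witnesses weak compactness.

Finally, the $\tau_N^{1/2}$ are unit vectors in the space $L^2(m\times m)$ of Hilbert--Schmidt operators. They are asymptotically invariant by the Powers--St\o rmer inequality $\|a^{1/2}-b^{1/2}\|_2^2\le\|a-b\|_1$. If $m$ has no atoms, then neither has $\Phi_*m$. So $\tau_N\to0$ in operator norm by Proposition~\ref{prop:invariance}b), and the vectors $\tau_N^{1/2}$ tend weakly to $0$. This excludes a spectral gap.
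\end{proof}

\section{Specializing to discrete spectrum}\label{sec:discrete}

\subsection{The dichotomy}

Let $\mu\in\cM$ have discrete spectrum and no atoms. Let $G$ be the completion of $(\Z,\delta_\mu)$, an infinite compact abelian group. Denote its Haar measure by $\lambda$ and the image of $1$ by $\alpha$. A \emph{window} is a Borel function $f$ on $G$ with finitely many values. Write $\mu_f$ for the law of the coding $(f(g+n\alpha))_{n\in\Z}$ under $\lambda$, and
\[
d_f(g):=\lambda\{g':f(g'+g)\ne f(g')\}.
\]
The function $d_f$ is continuous, symmetric and subadditive, and $d_f(n\alpha)=\delta_{\mu_f}(n)$.

By Subsection~\ref{subsec:geometry}, $\mu=\mu_f$ for a window $f$ whose coding is injective almost everywhere. We fix this $f$ and put $d=d_f$, so that $d(g)>0$ for $g\ne0$. Likewise every member of $\cC(\mu)$ comes from a window $f'$ with a.e.\ injective coding and $C^{-1}d\le d_{f'}\le Cd$.

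We call $\mu$ an \emph{interval coding} if $G=\T\times\Delta$ with $\Delta$ finite, and $f$ agrees a.e.\ with a step function with finitely many discontinuities. In that case let $O(f)\subset G$ be the union of the $\alpha$-orbits of its jump points.

\begin{theorem}\label{theo:dichotomy}
\begin{enumerate}[a)]
\item If $\mu$ is an interval coding, then so is every member of $\cC(\mu)$. Two members $\mu_{f_1},\mu_{f_2}$ are block code isomorphic if and only if $O(f_2)$ is a translate of $O(f_1)$. The relation $\cong$ on $\cC(\mu)$ is hyperfinite.
\item Suppose that $\mu$ is not an interval coding, and let $\Theta=\Z/2\Z*\Z/2\Z*\Z/2\Z$. There are a profinite group $K$ with dense subgroup $\Theta$, an action of $\Theta\times\Theta$ by automorphisms of a full shift, and a continuous equivariant injection $K\times K\to\cC(\mu)$. The relation $\cong$ on $\cC(\mu)$ is not treeable, and $E_{\infty T}$ is not reducible to it.
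\end{enumerate}
\end{theorem}

\begin{example}
Sturmian measures fall under a). Part b) applies whenever $G$ is an odometer, hence to every aperiodic Mirsky measure of a $\mathcal B$-free set and in particular to the square-free numbers. It also applies to the measures $\mu_s$ of \cite[Sec.~4]{KK}, because their amorphic complexity exceeds $1$.
\end{example}

\subsection{Interval codings}

The invariant in part a) is the one known from Markley's classification of Denjoy homeomorphisms \cite{Ma}. We include the short argument.

\begin{proof}[Proof of Theorem~\ref{theo:dichotomy}a)]
A function $\phi\in L^1(\T)$ satisfies $\|\phi(\cdot+t)-\phi\|_{L^1}=O(|t|)$ if and only if it agrees a.e.\ with a function of bounded variation. For a window $f'$ on $\T\times\Delta$ this gives
\begin{equation}\label{eq:BV}
d_{f'}(t,0)=O(|t|)\quad\Longleftrightarrow\quad f'\text{ agrees a.e.\ with a step function.}
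\end{equation}
The first assertion follows.

Let $\cA(f)$ be the Boolean algebra, modulo null sets, generated by the sets $\{f=a\}+n\alpha$. It is contained in the algebra of finite unions of arcs with endpoints in $O(f)$. The Stone space of the latter is $G$ with each point of $O(f)$ doubled. Now $\cA(f)$ separates the two copies of a doubled point. It also separates points above $g\ne g'$. Indeed, $d(g'-g)>0$, so $f(u)\ne f(u+g'-g)$ for $u$ in a non-empty open set on which both sides are constant, and the orbit of $g$ visits this set. By Stone duality the two algebras coincide. The same holds for $f_1$ and $f_2$.

Every measure-preserving map of $G$ which commutes with the rotation is a.e.\ a translation. Hence $\mu_{f_1}\cong\mu_{f_2}$ if and only if $\cA(f_1)=\cA(f_2(\cdot+t))$ for some $t\in G$, that is, if and only if $O(f_2)=O(f_1)+t$.

Each member of $\cC(\mu)$ comes from only finitely many step functions with a jump at $0$, so one of them can be selected in a Borel way. On the measures with exactly $k$ orbits of jump points, choosing one point from each orbit reduces $\cong$ to the orbit relation of $\Z^k\rtimes\mathrm{Sym}(k)$ on $G^k/\{(g,\dots,g)\}$. Borel actions of finitely generated virtually abelian groups are hyperfinite \cite[Sec.~1]{JKL}.
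\end{proof}

\subsection{Construction of the windows}

In all other cases there is room for infinitely many modifications of a window within one geometry class.

\begin{lemma}\label{lemma:thin}
Suppose that $\mu$ is not an interval coding. Then there are an infinite quotient group $G'$ of $G$, a constant $C$, and a neighbourhood base $V_1\supseteq V_2\supseteq\dots$ of $0$ in $G'$, consisting of open sets with null boundary, such that
\begin{equation}\label{eq:thin}
\sum_{k\ge1}\lambda\big(V_k\triangle(V_k+g)\big)\le C\,d(g)\qquad(g\in G).
\end{equation}
Here, and below, sets and functions on $G'$ are identified with their lifts to $G$.
\end{lemma}
\noindent The proof is given in Subsection~\ref{subsec:thin}. We use the lemma together with the following observation. If a window $\phi'$ arises from $\phi$ by assigning a constant value on a translate of $V$, then
\begin{equation}\label{eq:edit}
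d_{\phi'}(g)\le d_\phi(g)+\lambda(V\triangle(V+g)).
\end{equation}

The group $\Theta=\langle s_1,s_2,s_3\rangle$ will move markers along labelled paths.\footnote{Such actions are standard, compare \cite{vD,KR}. Measure-preserving actions of groups of automorphisms are used in \cite{DKPS} to bound the complexity of conjugacy from below for subshifts with specification. The point here is to stay inside an arbitrary prescribed geometry class.} Given $y\in\{0,1,2,3\}^\Z$, let $s_a$ act on $\Z$ by exchanging $i$ and $i+1$ whenever $y_i=a$, $y_{i-1}\ne a$ and $y_{i+1}\ne a$. Let it act on pairs $(y,h)$, $h\in\{0,1\}^\Z$, by fixing $y$ and permuting the entries of $h$ accordingly. This is an action of $\Theta$ by automorphisms of a full shift. If $y_0=y_R=0$, then $\{1,\dots,R\}$ is invariant. The action on it depends only on $y_1,\dots,y_{R-1}$, and the action outside does not depend on these labels.

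Call a word $w=a_1\dots a_\ell$ over $\{1,2,3\}$ \emph{reduced} if neighbouring letters differ. The labels $0w0$ define an action of $\Theta$ on $J_w=\{1,\dots,\ell+1\}$ in which $s_{a_\ell}\cdots s_{a_1}$ maps $1$ to $\ell+1$. So $\Theta$ embeds in $\prod_w\mathrm{Sym}(J_w)$, where $w$ runs through the non-empty reduced words. Let $K$ be its closure. Each finite orbit in $\Z$ is a point or a copy of some $J_w$. Hence the action extends to $K$ on all pairs $(y,h)$ for which the zeros of $y$ have bounded gaps.

\begin{proof}[Proof of Theorem~\ref{theo:dichotomy}b)]
Enumerate all pairs $(w,j)$ with $j\in J_w$ as $(w_n,j_n)_{n\ge1}$. We construct windows $y^{(n)}:G'\to\{0,1,2,3\}$ and $h^{(n)}:G'\to\{0,1\}$, starting from $y^{(0)}=h^{(0)}=0$. Step $n$ assigns constant values on finitely many translates of sets $V_k$, all inside a set $T_n$ with null boundary and $\lambda(T_n)\le4^{-n}$. It also produces a set $U_n$ of positive measure.

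Consequently $y^{(n)}$ vanishes on a non-empty open set, so its zeros have bounded gaps along all orbits. For $\kappa\in K$ we may thus apply $\kappa$ to the coding of $(y^{(n)},h^{(n)})$. The result is the coding of a pair $(y^{(n)},h^{(n)}_\kappa)$, and $\kappa\mapsto h^{(n)}_\kappa$ is locally constant.

\emph{Step $n$.} Write $w_n=a_1\dots a_\ell$ and put $a_i=0$ for $i>\ell$. Choose $v\in G'$ and $R>\ell$ such that $y^{(n-1)}(v)=y^{(n-1)}(v+R\alpha)=0$ and the orbit of $v$ avoids the boundaries of all sets used so far. Choose $k$ larger than all indices used so far, and so large that
\begin{itemize}
\item the sets $v+i\alpha+V_k$ $(0\le i\le R)$ are pairwise disjoint,
\item $y^{(n-1)}$ and $h^{(n-1)}$ are constant on each of them, and
\item their union $T_n$ satisfies $\lambda(T_n)\le4^{-n}\min\{1,\lambda(U_1),\dots,\lambda(U_{n-1})\}$.
\end{itemize}
Put $U_n=v+V_{k+2R}$, and make the following assignments in this order:
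\begin{align*}
h&:=0&&\text{on }v+i\alpha+V_{k+i}&&(1\le i\le R),\\
y&:=a_i&&\text{on }v+i\alpha+V_{k+R+i}&&(1\le i<R),\\
h&:=1&&\text{on }j_n\alpha+U_n .
\end{align*}

\emph{The effect on $h_\kappa$.} For $g\in v+V_k$ consider the block of positions $g+\alpha,\dots,g+R\alpha$. It is bounded by two labels $0$, which are not changed. Let $\pi$ be the permutation of $\{1,\dots,R\}$ induced by $\kappa$ under the old labels; it does not depend on $g$. Since the $V_k$ decrease, labels in the block are changed only if all old markers have been removed from it, and the new marker is inserted only if all new labels are in place. Therefore $h^{(n)}_\kappa$ arises from $h^{(n-1)}_\kappa$ by assigning the value $0$ on the sets $v+\pi(i)\alpha+V_{k+i}$ $(1\le i\le R)$ and then the value $1$ on $\kappa(j_n)\alpha+U_n$. Here $\kappa(j_n)\in J_{w_n}$.

So each $V_k$ is used at most once in the construction of $y^{(n)}$ and of $h^{(n)}_\kappa$. As $\sum\lambda(T_n)<\infty$, these windows converge a.e.\ to windows $y$ and $h_\kappa$, and the convergence in measure is uniform in $\kappa$. By \eqref{eq:thin} and \eqref{eq:edit}, $d_y\le Cd$ and $d_{h_\kappa}\le Cd$.

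\emph{The embedding.} Let $\nu_{\kappa,\kappa'}$ be the measure of the window $\phi=(f,y,h_\kappa,h_{\kappa'})$. Then $d\le d_\phi\le(1+3C)d$, so $\nu_{\kappa,\kappa'}\in\cC(\mu)$. This measure depends continuously on $(\kappa,\kappa')$. Let the two factors of $\Theta\times\Theta$ act on the two marker coordinates. Passing to the limit from the finite stages gives
\[
(\theta,\theta')_*\nu_{\kappa,\kappa'}=\nu_{\theta\kappa,\theta'\kappa'} .
\]

The coding of $f$ is a.e.\ injective, so $\nu_{\kappa,\kappa'}$ determines $h_\kappa$ and $h_{\kappa'}$ almost everywhere. Consider step $n$. The sets $U_n+i\alpha$ $(1\le i\le R)$ are disjoint, and $\sum_{n'>n}\lambda(T_{n'})<\lambda(U_n)$. Hence for a set of $g\in U_n$ of positive measure, no later step touches the block of $g$. For such $g$ and $1\le i\le R$ we have $h_\kappa(g+i\alpha)=1$ exactly when $i=\kappa(j_n)$. So $h_\kappa$ determines the action of $\kappa$ on every $J_w$, and the map $(\kappa,\kappa')\mapsto\nu_{\kappa,\kappa'}$ is injective.

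Thus $\cong$ on $\cC(\mu)$ contains a copy of the orbit relation of the translation action of $\Theta\times\Theta$ on $K\times K$. This action is free and preserves Haar measure. By \cite{Ga}, a free measure-preserving action of a product of two groups with elements of infinite order has cost $1$, and a treeable relation of cost $1$ is amenable. As $\Theta$ is not amenable, our relation is not treeable. The last assertion follows from Corollary~\ref{coro:rigidity}.
\end{proof}

\begin{remark}
Later steps of the construction overwrite the markers of earlier steps on arbitrarily long intervals. So the supports of the measures $\nu_{\kappa,\kappa'}$ are not minimal, and the construction gives no lower bound for $\cS$.
\end{remark}

\section{Some proofs}\label{sec:proofs}

\subsection{Proof of Lemma~\ref{lemma:choice}}\label{subsec:choice}

Write $H_n(\mu)$ for the entropy of $\mu|_n$. If $\Phi$ maps to $\cM$, property b) is trivial. So let $X$ be a minimal subshift with $p_X(n)$ words of length $n$ and topological entropy $h(X)$. Let $M(X)$ be the non-empty convex set of its measures of maximal entropy. We choose a mixture which tells as much as possible about its ergodic component. This is modelled on the uniqueness of the capacity-achieving output distribution of a channel.

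For $\mu\in M(X)$ with ergodic decomposition $\mu=\int\vartheta\,dP_\mu(\vartheta)$ let
\[
I_n(\mu)=H_n(\mu)-\int H_n(\vartheta)\,dP_\mu(\vartheta),\qquad
\Psi_N(\mu)=\frac1N\sum_{n=N}^{2N-1}I_n(\mu).
\]
The number $I_n(\mu)$ is the mutual information between the ergodic component and $(x_1,\dots,x_n)$. It is non-decreasing in $n$, and
\[
0\le I_n(\mu)\le\log p_X(n)-n\,h(X)=o(n).
\]
Choose $\mu_X^N\in M(X)$ with $\Psi_N(\mu_X^N)\ge\sup_{M(X)}\Psi_N-1/N$. The function $\Psi_N$ and the set $\{(X,\mu):\mu\in M(X)\}$ are Borel. So by the Jankov--von Neumann theorem \cite[18.1]{Ke} the choice can be made universally measurable in $X$. Put $\mu_z^N=\mu^N_{\Phi(z)}$.

\emph{Property b).} Let $F:X\to Y$ be a conjugacy such that $F$ and $F^{-1}$ have radius at most $r$. It maps $M(X)$ onto $M(Y)$ and respects ergodic decompositions. Hence $I_n(F_*\mu)\le I_{n+2r}(\mu)$, and telescoping gives
\[
\Psi_N(F_*\mu)\le\Psi_N(\mu)+\frac{2r}N\,I_{2N+2r}(\mu)=\Psi_N(\mu)+o(1),
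\]
uniformly in $\mu\in M(X)$. The same holds for $F^{-1}$. So both $\nu=F_*\mu_X^N$ and $\nu'=\mu_Y^N$ maximize $\Psi_N$ on $M(Y)$ up to $o(1)$. The ergodic decomposition is affine, so for $n\ge N$ Pinsker's inequality yields
\[
I_n\Big(\frac{\nu+\nu'}2\Big)-\frac{I_n(\nu)+I_n(\nu')}2
=H_n\Big(\frac{\nu+\nu'}2\Big)-\frac{H_n(\nu)+H_n(\nu')}2
\ge\frac18\big\|\nu|_N-\nu'|_N\big\|_1^2 .
\]
Since $(\nu+\nu')/2\in M(Y)$, the average of the left side over $N\le n<2N$ is at most $o(1)$. This proves b).

\emph{Property c).} Let $h(z)$ be the measure-theoretic, respectively topological, entropy of $\Phi(z)$. Then $H(x_1,\dots,x_N\mid z)\ge N\int h\,dm$. Fix $k$, and put $e_k(z)=H_k(\Phi(z))$, respectively $e_k(z)=\log p_{\Phi(z)}(k)$. There is a finite partition $\cP$, independent of $N$, with
\[
H(x_1,\dots,x_k\mid\cP)\le\int e_k\,dm+1 .
\]
For measures, take $\cP$ so that $\Phi(z)|_k$ varies very little on each atom. For subshifts, partition according to the set of words of length $k$. By stationarity and subadditivity,
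\[
H(x_1,\dots,x_N)\le H(\cP)+\lceil N/k\rceil\Big(\int e_k\,dm+1\Big).
\]
Therefore $\limsup_N\frac1NI(z;x_1,\dots,x_N)\le\int(e_k/k-h)\,dm+1/k$. The right side tends to $0$ as $k\to\infty$ by dominated convergence.\qed

\subsection{Proof of Lemma~\ref{lemma:thin}}\label{subsec:thin}

Let $\Lambda$ be the dual group of $G$. We regard characters as maps to $\T=\mathbb R/\Z$, and write $|t|$ for the distance of $t\in\T$ to $0$. Each $\chi\in\Lambda$ satisfies
\begin{equation}\label{eq:characters}
|\chi(g)|\le L_\chi\,d(g)\qquad(g\in G)
\end{equation}
for some constant $L_\chi$. Indeed, if $c\ne0$ is the Fourier coefficient of some $1_{\{f=a\}}$ at $\chi$, then $|c|\,|e^{2\pi i\chi(g)}-1|\le d(g)$. These characters generate $\Lambda$, because $d$ vanishes on their common kernel, and \eqref{eq:characters} is stable under sums and differences.

Put $\Lip(V)=\sup_{g\ne0}\lambda(V\triangle(V+g))/d(g)$. In the first three cases below we find, inside any given neighbourhood of $0$ in $G'$, an open neighbourhood with null boundary and arbitrarily small $\Lip(V)$. One can then choose the $V_k$ inductively with $\Lip(V_k)\le2^{-k}$.

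\medskip\noindent
\emph{1) $\Lambda$ has rank at least two.} Two independent characters $\chi_1,\chi_2$ map $G$ onto $G'=\T^2$. For $V=(-t,t)^2$, \eqref{eq:characters} gives $\Lip(V)\le4t(L_{\chi_1}+L_{\chi_2})$.

\medskip\noindent
\emph{2) $\Lambda$ has rank one and is not finitely generated.} Let $G'=G$, and fix $\chi\in\Lambda$ of infinite order. Choose a finitely generated subgroup $\Lambda_*\ni\chi$ whose annihilator lies in the given neighbourhood, and such that $q=[\Lambda_*:\Z\chi]$ is large. The dual $G_*$ of $\Lambda_*$ is a quotient of $G$, and $\chi:G_*\to\T$ is a covering of degree $q$. For $t\le1/8$ let $V(t)\subset G$ be the lift of the component of $0$ in $\chi^{-1}(-t,t)\subset G_*$.

For $g\in V(1/8)$ we have $\lambda(V(t)\triangle(V(t)+g))\le2|\chi(g)|/q$. Outside $V(1/8)$, $d$ is bounded below by some $c_*>0$. So $\Lip(V(t))\le\max\{2L_\chi/q,\,4t/c_*\}$. Now take $t$ small.

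\medskip\noindent
\emph{3) $\Lambda$ has rank one and is finitely generated.} Then $G'=G=\T\times\Delta$. Suppose that $d(t_j,0)\le L|t_j|$ for a sequence of non-zero $t_j\to0$. Approximating any $t$ by multiples of $t_j$, subadditivity and continuity give $d(t,0)\le L|t|$. By \eqref{eq:BV}, $\mu$ would be an interval coding. Hence $|t|/d(t,0)\to0$ as $t\to0$. For $V=(-t,t)\times\{0\}$ and $\eta>0$,
\[
\Lip(V)\le\max\Big\{\sup_{0<|u|<\eta}\frac{2|u|}{d(u,0)},\ \frac{4t}{c_\eta}\Big\},
\]
where $c_\eta>0$ is the minimum of $d$ outside $(-\eta,\eta)\times\{0\}$. Take first $\eta$ and then $t$ small.

\medskip\noindent
\emph{4) $\Lambda$ is a torsion group.} Then $G'=G$ is profinite. For $\epsilon>0$ let $G(\epsilon)$ be the open subgroup generated by $\{d<\epsilon\}$. As $\epsilon$ decreases to $0$, these groups run through a chain $G=G_0\supsetneq G_1\supsetneq\dots$, which is a neighbourhood base of $0$. Put $p_k=[G:G_k]$ and $\epsilon_k=\inf\{\epsilon:G(\epsilon)=G_{k-1}\}$. Then $G(\epsilon_k)=G_k$, and
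\begin{equation}\label{eq:chain}
d\ge\epsilon_k\text{ outside }G_k,\qquad G_{k-1}\text{ is generated by elements with }d<2\epsilon_k .
\end{equation}
Let $c=1/20$. We claim that $\epsilon_kp_k>c$ for infinitely many $k$.

Suppose that $\epsilon_kp_k\le c$ for all $k\ge k_0$. For such $k$, each element of $G_{k-1}$ is congruent modulo $G_k$ to a sum of at most $p_k/p_{k-1}$ generators as in \eqref{eq:chain}. This sum has $d\le2c/p_{k-1}$. Summing over the levels gives $d\le4c/p_k$ on $G_k$ for $k\ge k_0$.

Let $f_k$ take, on each coset of $G_k$, a most frequent value of $f$ on that coset. The measure of $\{f\ne f_k\}$ is at most the average of $d$ over $G_k$, hence at most $4c/p_k$. If $k>k_0$ and $g$ is one of the generators of $G_{k-1}$, it follows that
\[
d_{f_k}(g)\le2\epsilon_k+8c/p_k\le10c/p_k<1/p_k .
\]
The left side is a multiple of $1/p_k$, so it vanishes. Thus $f_k$ is $G_{k-1}$-invariant. It differs from $f_{k-1}$ on a set of measure at most $6c/p_{k-1}<1/p_{k-1}$, so $f_k=f_{k-1}$. Hence $f=f_{k_0}$ a.e., and $d$ vanishes on $G_{k_0}\ne\{0\}$. This contradiction proves the claim.

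Let $V_1\supset V_2\supset\dots$ be the groups $G_k$ with $\epsilon_kp_k>c$. Given $g\ne0$, let $G_k$ be the first of them that does not contain $g$. The earlier ones contribute nothing to \eqref{eq:thin}, and the others contribute in total at most
\[
4/p_k\le80\,\epsilon_k\le80\,d(g).
\]
This completes the proof.\qed

\end{document}
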